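\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Morse}{Morse}
\DeclareMathOperator{\SM}{SM}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\gen}{gen}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}{Corollary}[subsection]
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{lemmasec}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[subsection]

\title{The stable Morse number is the least number of\\ non-degenerate fixed points on symplectically aspherical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

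\begin{document}
\maketitle

\begin{abstract}
We determine the least number of fixed points of a non-degenerate Hamiltonian diffeomorphism of a closed symplectically aspherical manifold of dimension at least $8$: it is the stable Morse number. Near the identity, this number is the exact minimum on every closed symplectic manifold of dimension at least $8$, and the same holds for translated points on every prequantization space over such a manifold. It follows that the Morse forms of the conjectures of Arnold and Sandon fail, by an arbitrarily large margin, for symplectically aspherical projective manifolds and their prequantizations. They already fail for maps arbitrarily $C^0$-close to the identity. The proof uses a full turn around a symplectic hypersurface, which stabilizes a Morse function without adding any variable.
\end{abstract}

\section{Introduction and result}\label{sec1}

\subsection{The main result}\label{sec1.1}

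For a closed manifold $X$, let $\Crit(X)$ and $\Morse(X)$ be the least numbers of critical points of a smooth function and of a Morse function on $X$. The Arnold conjecture \cite{Arn65,Arn86} predicts at least $\Crit(M)$ fixed points for a Hamiltonian diffeomorphism of a closed symplectic manifold $(M,\omega)$. Its \textbf{Morse form} reads:
\begin{center}
\textit{A non-degenerate Hamiltonian diffeomorphism of $M$ has at least $\Morse(M)$ fixed points.}
\end{center}
All manifolds $M$ below are closed and connected.

Sandon \cite{San13} proposed a contact counterpart. We consider it on a \textbf{prequantization space}, that is, a principal circle bundle $\pi:V\to M$ with a contact form $\alpha$ such that $d\alpha=\pi^*\omega$ and the Reeb field $R$ generates the action. Let $\phi$ be a contactomorphism, with $\phi^*\alpha=e^{\kappa}\alpha$. Its \textbf{translated points} are the solutions of
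\begin{equation}\label{eq1}
\pi(\phi(x))=\pi(x),\qquad \kappa(x)=0,
\end{equation}
and $\phi$ is \textbf{non-degenerate} if all the solutions are transverse. For $\phi$ contact isotopic to the identity, Sandon's conjecture predicts at least $\Crit(V)$ translated points. Its Morse form predicts $\Morse(V)$ of them when $\phi$ is non-degenerate.

The known estimates often stop short of these predictions. Over monotone toric bases other than projective space, Tervil \cite{Ter18}, following Givental \cite{Giv95}, obtains the minimal Chern number as a lower bound, and draws attention to the gap with the conjectured value. We now know that gaps of this kind can be real. Cant \cite{Can22} found contactomorphisms of spheres without translated points. The bound $\Crit(M)$ fails on the quadric threefold \cite{OAIa}, on $S^2\times S^2$ \cite{Jia26}, and on further manifolds \cite{BK26,One26}. The Morse form fails on certain manifolds of dimension $12$ \cite{OAIb} and $22$ \cite{OAIc}. The problem is thus to find the true minimum.

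As far as we know, these examples leave untouched the two classical settings of the conjecture. The first is that of \textbf{symplectically aspherical} manifolds, on which $[\omega]$ and $c_1$ vanish on $\pi_2(M)$. There the bound $\Crit(M)$ is a theorem of Rudyak and Oprea \cite{RO99}, building on \cite{Flo89,Hof88}, but the Morse form has remained open. The second is that of maps close to the identity. We call an isotopy $\{\phi_t\}_{t\in[0,1]}$ starting at the identity \textbf{$\delta$-small} if $\operatorname{dist}(\phi_t(x),x)\le\delta$ for all $x$ and $t$, and, in the contact case, $|\kappa_t|\le\delta$.

In both settings the best known bound is the \textbf{stable Morse number} $\SM(X)\le\Morse(X)$. It is the least number of critical points of a Morse function on $X\times\R^k$, $k\geq 0$, which coincides with a non-degenerate quadratic form on $\R^k$ outside a compact set. The precise statements are the following.
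\begin{enumerate}
\item[(L1)] If $M$ is symplectically aspherical, every non-degenerate Hamiltonian diffeomorphism of $M$ has at least $\SM(M)$ fixed points (Dimitroglou Rizell and Golovko \cite[Corollary 1.4]{DRG17}).
\item[(L2)] For any $M$ and any sufficiently small $\delta$, a non-degenerate time-$1$ map of a $\delta$-small Hamiltonian isotopy has at least $\SM(M)$ fixed points. Likewise, a non-degenerate time-$1$ map of a $\delta$-small contact isotopy of $V$ has at least $\SM(V)$ translated points. This follows from the theory of generating functions, see section \ref{sec2.3}.
\end{enumerate}
We prove that these bounds are always attained in dimension at least $8$.

\begin{theorem}\label{thmA}
Let $(M,\omega)$ be a closed connected symplectic manifold of dimension at least $8$, and let $\delta>0$.
\begin{enumerate}[(i)]
\item There is a $\delta$-small Hamiltonian isotopy of $M$ whose time-$1$ map is non-degenerate and has exactly $\SM(M)$ fixed points.
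\item On any prequantization space $V$ over $M$, there is a $\delta$-small contact isotopy whose time-$1$ map is non-degenerate and has exactly $\SM(V)$ translated points.
\end{enumerate}
\end{theorem}

Together with (L1) and (L2), this solves the non-degenerate problem in both settings.

\begin{corollary}\label{corA}
Suppose that $\dim M\geq 8$. If $M$ is symplectically aspherical, the least number of fixed points of a non-degenerate Hamiltonian diffeomorphism of $M$ is exactly $\SM(M)$. For arbitrary $M$ and small $\delta$, among non-degenerate time-$1$ maps of $\delta$-small isotopies, the least number of fixed points on $M$ is $\SM(M)$, and the least number of translated points on $V$ is $\SM(V)$.
\end{corollary}

Damian \cite{Dam02} discovered that $\SM(X)$ can be smaller than $\Morse(X)$. Using the groups on which his examples are based, we show that asphericity does not prevent this.

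\begin{theorem}\label{thmB}
For all $n\geq4$ and $k\geq1$, there are a symplectically aspherical projective manifold $(M,\omega)$ of real dimension $2n$ and a prequantization space $V$ over it such that
$$
\SM(M)\le\Morse(M)-k\qquad\text{and}\qquad \SM(V)\le\Morse(V)-k.
$$
Hence the Morse form of the Arnold conjecture fails on $M$, and that of Sandon's conjecture fails on $V$, for time-$1$ maps of $\delta$-small isotopies with $\delta$ arbitrarily small.
\end{theorem}

\begin{remark}
Both Morse forms hold for isotopies which are small in the $C^2$ topology, since the time-$1$ map then has a generating function with no auxiliary variable. The difficulty in Theorem \ref{thmA} is that a function on $M\times\R^k$ generates a Lagrangian which has no reason to be the graph of a map. Note also that (L1) is false for general $M$ by \cite{OAIc}, so the first statement of Corollary \ref{corA} needs a hypothesis on $M$.
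\end{remark}

\subsection{Overview of the paper and proof of the theorem}\label{sec1.2}

We treat the two parts of Theorem \ref{thmA} together. From now on $X$ is either $M$ or $V$, and $d=\dim X\geq8$. A \textbf{closing point} is a fixed point if $X=M$, and a translated point if $X=V$.

\subsubsection*{The algebraic minimum}

For a compact connected manifold $Y$, let $C(Y)$ be the based chain complex of its universal cover over $\Z[\pi_1Y]$. It is well defined up to simple homotopy equivalence. Let $\mu(X)$ be the least total rank of a finite based free complex simply equivalent to $C(X)$. A Morse function on $X\times\R^k$ as above gives such a complex, after a shift of degrees (see \cite{Dam02}). Therefore
\begin{equation}\label{eq2}
\mu(X)\le\SM(X).
\end{equation}
Ordinary handle theory realizes a minimal complex, except near its two ends.

\begin{proposition}\label{propA}
The manifold $X$ has an ordered handle decomposition with the following property. Let $B_-$ be the union of the handles of index at most $3$, let $B_+$ be the union of those of index at least $d-3$, and let $m$ be the number of remaining handles. Then there are complexes $A^\pm$, concentrated in degrees $[0,3]$ and simply equivalent to $C(B_\pm)$, such that
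$$\rk A^-+m+\rk A^+=\mu(X).$$
\end{proposition}

\subsubsection*{Moving the two ends onto a hypersurface}

Let $D\subset M$ be a symplectic submanifold of codimension $2$, not necessarily closed. We put $\Sigma=D$ if $X=M$, and $\Sigma=\pi^{-1}(D)$ if $X=V$.

\begin{proposition}\label{propB}
There are such a $D$ and disjoint compact submanifolds $N_\pm\subset\Sigma$ of codimension $0$, made of handles of index at most $3$, such that an isotopy of $X$ takes $B_\pm$ to the normal disc bundles over $N_\pm$, with corners rounded.
\end{proposition}

Let $N$ be one of the $N_\pm$. Choose a function $s$ on a neighborhood of $N$ in $\Sigma$ such that $N=\{s\le0\}$, the set $\{s\le1\}$ is compact, and $ds\neq0$ on $\{0\le s\le1\}$. Extend $s$ to the normal disc bundle, constant on the fibers. Let $\rho\geq0$ be the Hamiltonian which rotates the fibers with period $1$ and vanishes on $\Sigma$ (see section \ref{sec2.3}). Fix a smooth function $g$ with $g(s)=0$ for $s\le0$ and $g'(s)>0$ for $s>0$.

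The functions $g(s)+\rho$ and $g(s)-\rho$ both have $N$ as their critical set. The first is minimal along $N$, and its Morse perturbations are constrained by the number of generators of $\pi_1(N)$. The second has two extra negative directions, and these remove all non-abelian constraints.

\begin{proposition}\label{propC}
Let $N$ be one of the $N_\pm$, and let $A$ be a complex in degrees $[0,3]$ simply equivalent to $C(N)$. Then $g(s)-\rho$ can be modified, in an arbitrarily small compact neighborhood of $N$, into a function with exactly $\rk A$ critical points, all non-degenerate.
\end{proposition}

\subsubsection*{The full turn}

For Morse functions, $g+\rho$ cannot be exchanged for $g-\rho$. For maps it can. Indeed, a rotation by the angle $\epsilon$ can be increased to $1-\epsilon$ without ever fixing a point off the axis, and the latter is the rotation by $-\epsilon$. That a full turn shifts the index by two is of course classical. The point here is to use it as a substitute for stabilization along the $3$-skeleton.

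\begin{proposition}\label{propD}
Suppose that $X$ is obtained from the disc bundles over $N_-$ and $N_+$ by inserting a cobordism with $m$ handles. Suppose that $g(s)-\rho$ can be modified, in arbitrarily small compact neighborhoods of $N_\pm$, into a Morse function with $a_\pm$ critical points. Then for every $\delta>0$ there is a $\delta$-small Hamiltonian, respectively contact, isotopy of $X$ whose time-$1$ map is non-degenerate and has exactly $a_-+m+a_+$ closing points.
\end{proposition}

\subsubsection*{Proof of the main theorem}

\begin{proof}
Take the decomposition of Proposition \ref{propA}, and place $B_\pm$ as in Proposition \ref{propB}. As $B_\pm$ is a disc bundle over $N_\pm$, the complex $A^\pm$ is simply equivalent to $C(N_\pm)$. By Proposition \ref{propC}, the hypothesis of Proposition \ref{propD} holds with $a_\pm=\rk A^\pm$. For every $\delta$, we obtain a $\delta$-small isotopy whose time-$1$ map is non-degenerate and has exactly $\mu(X)$ closing points. For small $\delta$, (L2) gives $\SM(X)\le\mu(X)$. By \eqref{eq2}, we conclude that $\mu(X)=\SM(X)$.
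\end{proof}

Propositions \ref{propA}--\ref{propC} are proved in section \ref{sec3}, Proposition \ref{propD} in section \ref{sec4}, and Theorem \ref{thmB} in section \ref{sec5}.

\medskip
\noindent\textbf{Discussion.} Our method does not cover $\dim M=4$ or $6$, where there is not enough room for the two ends. We do not prove the contact analogue of (L1), so on $V$ the exact minimum is established only near the identity. Finally, all our maps are non-degenerate, and we claim nothing new about the bounds $\Crit(M)$ and $\Crit(V)$.

\section{Preliminaries}\label{sec2}

\subsection{Based complexes}\label{sec2.1}

Let $\Lambda=\Z[\Gamma]$ be a group ring. All complexes are finite, free and based over $\Lambda$. A chain equivalence is \textbf{simple} if its Whitehead torsion vanishes \cite{Mil66}. A \textbf{trivial complex} is a direct sum of \textbf{pairs} $\Lambda\xrightarrow{1}\Lambda$, each placed in two adjacent degrees. A matrix is \textbf{elementary} if it is a product of transvections, permutation matrices and diagonal matrices with entries in $\pm\Gamma$. An isomorphism of complexes is elementary if it is so in each degree. The next two lemmas are classical (compare \cite{CS61}). We prove them in order to keep track of degrees.

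\begin{lemma}\label{lemfold}
If $A$ is simply equivalent to a complex in degrees $[0,d]$, $d\geq1$, then it is simply equivalent to a complex in degrees $[0,d]$ of the same total rank as $A$.
\end{lemma}

\begin{proof}
Suppose that the lowest degree $j$ of $A$ is negative. As $H_j(A)=0$, the map $\partial:A_{j+1}\to A_j$ has a section $\sigma$. Add the trivial complex $A_j\xrightarrow{1}A_j$ in degrees $j+2$ and $j+1$. The elements $(\sigma y,y)\in A_{j+1}\oplus A_j$, together with $A_j$ in degree $j$, form a subcomplex which is trivial after an elementary change of basis. The quotient is simply equivalent to $A$ and has the same rank, the generators of degree $j$ having moved to degree $j+2$. We repeat until the lowest degree is non-negative. The same argument for the dual complex moves generators of degree $j>d$ to degree $j-2$.
\end{proof}

\begin{lemma}\label{lemiso}
Let $C$ and $A$ be simply equivalent complexes in degrees $[a,b]$, with $a<b$. There are trivial complexes $E$ and $E'$ in degrees $[a,b]$ and an elementary isomorphism $C\oplus E\cong A\oplus E'$.
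\end{lemma}

\begin{proof}
Let $u:C\to A$ be a simple equivalence. Assume inductively that $u_j$ is an elementary isomorphism for all $j<i$, where $a\le i<b$.

Given $y\in A_i$, the cycle $u^{-1}\partial y$ is a boundary $\partial x$, because $u$ is injective in homology. The cycle $y-ux$ then lies in $u(C_i)+\partial A_{i+1}$, because $u$ is surjective in homology. Thus there are maps $\sigma:A_i\to C_i$ and $h:A_i\to A_{i+1}$ with $u\sigma+\partial h=1$.

In degrees $i+1$ and $i$, add $A_i\xrightarrow{1}A_i$ to $C$, and add $C_i\xrightarrow{1}C_i$ to $A$. Define $u'$ by $u'_j=u_j$ in the other degrees, and by
$$
u'_i(x,y)=\big(y+u(x-\sigma y),\,x-\sigma y\big),\qquad u'_{i+1}(x,y)=\big(ux+hy,\,\partial x-\sigma y\big).
$$
This is a chain map, and $u'_i$ is elementary. Composing $u'$ with the inclusion of $C$ and the projection to $A$ gives back $u$, so $u'$ is a simple equivalence. This completes the inductive step.

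In the end $u_j$ is elementary for $j<b$. Then $u_b$ is an isomorphism by the five lemma, and its Whitehead class vanishes. It becomes elementary after adding enough pairs in degrees $b$ and $b-1$ to both sides.
\end{proof}

\subsection{Handle decompositions}\label{sec2.2}

Our cobordisms $W$ are compact and connected. Besides the lower and upper ends $\partial_0W$ and $\partial_1W$, they may have a side boundary, near which they are products. An ordered handle decomposition of $W$ relative to $\partial_0W$ gives a based complex over $\Z[\pi_1W]$. We use three standard moves from the proof of the $s$-cobordism theorem (\cite{Mil65}, \cite{Ker65}, \cite[Chapter 1]{Luc02}). Here $\dim W=d\geq8$.
\begin{enumerate}
\item[(H1)] For $0\le i<d$, one can create a cancelling pair of handles of indices $i$ and $i+1$. Up to an elementary isomorphism, this adds a pair to the complex.
\end{enumerate}
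Assume now that all indices lie in $[2,d-2]$, and that $\pi_1(\partial_0W)\to\pi_1(W)$ is an isomorphism.
\begin{enumerate}
\item[(H2)] Any elementary change of basis is realized by handle slides and by choices of lifts and orientations.
\item[(H3)] Let $2\le i\le d-4$. If two handles of indices $i$ and $i+1$ span a pair which is a based direct summand of the complex, they can be cancelled. This removes that summand.
\end{enumerate}
These moves can be performed on a Morse function without changing it near $\partial W$.

\subsection{Closing points of small isotopies}\label{sec2.3}

Let $q:X\to M$ be the identity if $X=M$, and $\pi$ if $X=V$. A function $h$ on $X$ has a Hamiltonian, respectively contact, vector field $X_h$, with flow $\phi_h^t$. The conventions are $\omega(X_h,\cdot)=-dh$ on $M$, and $\alpha(X_h)=h$, $d\alpha(X_h,\cdot)=-dh+dh(R)\alpha$ on $V$. \emph{When $X=M$, all terms involving $R$ or $\kappa$ are to be omitted.} Put
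$$
v_h=\big(dq(X_h),\,dh(R)\big)\in q^*TM\oplus\R .
$$
The assignment $dh\mapsto v_h$ is an isomorphism of vector bundles. The conformal exponent $\kappa_t(x)$ of $\phi_h^t$ has time derivative $dh(R)$. Hence $v_h$ is the velocity of the path $\big(q(\phi_h^t(x)),\kappa_t(x)\big)$, and by \eqref{eq1} the closing points are those for which this path is closed.

\begin{lemma}\label{lemshort}
Let $F$ be a function on $X$, and let $Y\subset X$ be compact. Suppose that the critical points of $F$ in $Y$ are non-degenerate and interior to $Y$. For small $\epsilon>0$, the map $\phi_F^\epsilon$ has exactly one closing point near each of them, it is non-degenerate, and there is no other closing point in $Y$.
\end{lemma}

\begin{proof}
In local coordinates on $M$, the closing points are the zeros of $\epsilon^{-1}\big(q(\phi_F^\epsilon(x))-q(x),\kappa_\epsilon(x)\big)$. This map converges to $v_F$ in the $C^1$ topology as $\epsilon\to0$. The zeros of $v_F$ in $Y$ are the critical points of $F$, and they are transverse.
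\end{proof}

Let us recall why (L2) holds. The graphs of a $\delta$-small Hamiltonian isotopy stay in a Weinstein neighborhood of the diagonal, so they form a Hamiltonian isotopy of the zero section of $T^*M$. The graphs $(x,\phi_t(x),\kappa_t(x))$ of a $\delta$-small contact isotopy similarly form a Legendrian isotopy of the zero section of $J^1V$, see \cite{San13}. In both cases the last graph has a generating function quadratic at infinity \cite{LS85,Sik87,Cha95,Che96}. Its critical points give distinct closing points, and it is Morse if the time-$1$ map is non-degenerate.

Finally, we describe a neighborhood of $\Sigma$. By the symplectic neighborhood theorem, near a compact part of $D$ the manifold $M$ is a Hermitian disc bundle with projection $\bar p$ to $D$. The rotation of the fibers, with period $1$, is generated by a positive multiple $\rho$ of the squared norm. If $X=M$, put $p=\bar p$. If $X=V$, lift $\bar p$ to a projection $p$ onto $\Sigma$ by parallel transport along rays, and write $\rho$ for $\rho\circ\pi$. The contact flow of $\rho$ preserves $\alpha$, covers the rotation, and fixes $\Sigma$ pointwise. It is therefore the rotation of the fibers of $p$. In both cases $s$ is extended as $s\circ p$, and is invariant under the rotation.

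\section{The constructions}\label{sec3}

\subsection{Splitting off the two ends}

\begin{proof}[Proof of Proposition \ref{propA}]
By Lemma \ref{lemfold}, there is a complex $A$ in degrees $[0,d]$, of rank $\mu(X)$, simply equivalent to $C(X)$. Start from any ordered handle decomposition of $X$. By Lemma \ref{lemiso} and (H1), after creating cancelling pairs its complex is elementarily isomorphic to $A\oplus E'$, with $E'$ trivial in degrees $[0,d]$.

The handles of indices $3,\dots,d-3$ form a cobordism whose lower end is connected and has fundamental group $\pi_1(X)$. So (H2) and (H3) apply to it. By (H2), we arrange that the isomorphism with $A\oplus E'$ preserves the bases in degrees $3,\dots,d-3$. By (H3), we then cancel all the pairs of $E'$ in degrees $i$ and $i+1$ with $3\le i\le d-4$.

The resulting complex is elementarily isomorphic to $A\oplus E_-\oplus E_+$, where $E_-$ is trivial in degrees $[0,3]$ and $E_+$ is trivial in degrees $[d-3,d]$. Thus $m=\sum_{i=4}^{d-4}\rk A_i$. The complex $C(B_-)$ is the part of degree at most $3$, so it is simply equivalent to $A^-:=A_{\le3}$. Turning the decomposition upside down dualizes the complex. Hence $C(B_+)$ is simply equivalent to the dual $A^+$ of $A_{\geq d-3}$, placed in degrees $[0,3]$.
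\end{proof}

\subsection{The hypersurface}

\begin{proof}[Proof of Proposition \ref{propB}]
By Donaldson \cite[Theorem 1 and Proposition 39]{Don96}, $M^{2n}$ contains a closed symplectic submanifold $D_0$ of codimension $2$ with $\pi_i(M,D_0)=0$ for $i\le n-1$. If $[\omega]$ is not rational, one applies the theorem to a nearby rational form $\omega'$, with an $\omega'$-compatible almost complex structure tamed by $\omega$. The submanifolds obtained are approximately holomorphic, hence $\omega$-symplectic. As $n\geq4$, the inclusion of $\Sigma_0=q^{-1}(D_0)$ in $X$ is $3$-connected.

Regard $B_-\sqcup B_+$ as a handlebody with indices at most $3$. We move its handles of index $k$, for $k=0,\dots,3$ in turn. Suppose that those of index less than $k$ form the disc bundle $\nu(N)$ over a handlebody $N\subset\Sigma_0$ with indices less than $k$. Let $X'$ and $\Sigma'$ be the closures of $X\setminus\nu(N)$ and $\Sigma_0\setminus N$.

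The spine of $N$ has dimension at most $2$. Its codimension is thus at least $4$ in $\Sigma_0$ and at least $6$ in $X$. By general position, the inclusions $\Sigma'\subset\Sigma_0$ and $\partial N\subset N$ are $3$-connected, while $X'\subset X$ and $\partial X'\subset\nu(N)$ are $5$-connected. It follows that $\Sigma'\subset X'$ and $\partial N\subset\partial X'$ are $3$-connected. Hence the cores of the $k$-handles, seen as maps $(D^k,S^{k-1})\to(X',\partial X')$, are homotopic to maps into $(\Sigma',\partial N)$.

Unless $d=8$ and $k=3$, we have $2k<d-2$, so these maps can be made disjoint proper embeddings. As $d\geq2k+2$, the homotopy can be made an isotopy. By uniqueness of tubular neighborhoods, the $k$-handles become the disc bundles over tubular neighborhoods of the cores in $\Sigma'$. This proves the proposition for $d\geq9$, with $D=D_0$.

Suppose that $d=8$ and $k=3$, so that $X=M$. The cores can be made immersions into $\Sigma'$, with disjoint embedded boundaries and finitely many transverse interior double points. Thickening them gives a handlebody immersed in $D_0$, whose sheets overlap only near these points. At each double point, push one sheet slightly off $D_0$ in a normal direction. A $C^1$-small push yields an embedded submanifold of $M$, still symplectic. We take $D$ to be a slight enlargement of it. The cores are now embedded in $D$, and we conclude by the same isotopy as before.
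\end{proof}

\subsection{The stabilized model}

\begin{proof}[Proof of Proposition \ref{propC}]
For small $\eta>0$, consider
$$
W=\{\,|g-\rho|\le\eta,\ \ g\rho\le\eta^2\,\}.
$$
This is a compact neighborhood of $N$ on which $g,\rho\le2\eta$, so it shrinks to $N$ with $\eta$. On the side $\{g\rho=\eta^2\}$, the restriction of $g-\rho$ has no critical point. Thus $W$ is a cobordism as in section \ref{sec2.2}. Its lower end $\{g-\rho=-\eta\}$ is the circle bundle over a slight enlargement of $N$.

Since $N$ is connected, it has a self-indexing Morse function $f_N$ with one minimum and indices at most $3$, increasing in $s$ near $\partial N$ and on the outer collar. Add to $g-\rho$ a small positive multiple of $f_N\circ p$, cut off inside $W$ away from $N$. The critical points of the new function are those of $f_N$, with indices raised by $2$. The normal bundle is oriented, so the corresponding complex is the complex $C$ of $f_N$, shifted by $2$. In particular there is a single $2$-handle, and the other handles have indices $3$, $4$, $5$.

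Let $W'\subset W$ be the cobordism above the $2$-handle. It has no handle of index less than $3$ or more than $d-3$, so $\pi_1(\partial_0W')\cong\pi_1(W')\cong\pi_1(N)$. Its complex is $C/C_0$, shifted by $2$.

The basis of $A_0$ maps to coprime integers in $H_0(A)\cong\Z$. After an elementary change of basis, one basis element $e$ represents a generator. Let $u:C\to A$ be a simple equivalence, and let $x_0$ be the basis element of $C_0$. Up to the sign of $e$, the element $u(x_0)-e$ is a boundary. After a chain homotopy we may therefore assume that $u(x_0)=e$. Then $u$ induces a simple equivalence $C/C_0\to A/\Lambda e$ between complexes in degrees $[0,3]$.

Apply Lemma \ref{lemiso} to this equivalence, with degrees shifted to $[2,5]$. Create the pairs of $E$ in $W'$ by (H1), and realize the elementary isomorphism by (H2). The pairs of $E'$ lie in degrees $i$ and $i+1$ with $2\le i\le4\le d-4$, so we can cancel all of them by (H3). We are left with $\rk A-1$ handles in $W'$, hence with $\rk A$ critical points in $W$. The function has not been changed near $\partial W$.
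\end{proof}

\section{The full turn}\label{sec4}

This section is the proof of Proposition \ref{propD}. For small $r_*>0$, the sets $\{g(s)+\rho\le r_*\}$ are the disc bundles over $N_\pm$ with rounded corners, and we denote them again by $B_\pm$. By hypothesis there is a function $f$ on $X$ which equals $g(s)+\rho$ on $B_-$, equals a constant minus $g(s)+\rho$ on $B_+$, and has exactly $m$ other critical points, all non-degenerate. We describe everything on $B_-$. On $B_+$ the same discussion applies with the signs of all Hamiltonians reversed.

\medskip
\noindent\textbf{Step 1: the rotation.}
Fix $s_0\in(0,1/3)$ with $g(3s_0)<r_*/2$. Fix a non-increasing function $\chi$ with $\chi=1$ on $(-\infty,s_0]$ and $\chi=0$ on $[2s_0,\infty)$. Let $r<r_*/4$ be small, and choose $\beta:[0,\infty)\to[-r,0]$ with
$$
0\le\beta'\le1,\qquad \beta'=1\text{ on }[0,r/2],\qquad \beta=0\text{ on }[r,\infty).
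$$
Define $K=\chi(s)\beta(\rho)$ on $B_-$, $K=-\chi(s)\beta(\rho)$ on $B_+$, and $K=0$ elsewhere. For any function $h=h(s,\rho)$ we have
\begin{equation}\label{eq3}
X_h=\partial_sh\,X_s+\partial_\rho h\,X_\rho+(h-s\,\partial_sh-\rho\,\partial_\rho h)R,\qquad
v_h=\partial_sh\,v_s+\partial_\rho h\,v_\rho .
\end{equation}
The field $X_\rho$ is tangent to the fibers of $p$, and $d\rho(R)=0$. Hence $dp(X_K)$ and $dK(R)$ are $O(r)$. Moreover, $\rho\le r$ on $\supp K$. Along a trajectory of $K$ of duration $1$, the quantities $s$ and $\kappa$ therefore vary by $O(r)$, and the point stays within distance $O(\sqrt r)$ of its origin. The constants do not depend on $r$.

Let $U=\{s<s_0/2,\ \rho<r/2\}$. For small $r$, a trajectory of $K$ starting in $U$ stays in $\{s<s_0\}$, and $K=\rho+\beta(0)$ along it. Since the flow of $\rho$ has period $1$, we get:
\begin{equation}\label{eq4}
\text{on $U$, the map $\phi_K^1$ is the identity if $X=M$, and a constant Reeb shift if $X=V$.}
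\end{equation}

\medskip
\noindent\textbf{Step 2: the function.}
Put $F_0=f-2K$. On $B_-$ we have $\partial_sK=\chi'\beta\geq0$. This derivative is $O(r)$ and is supported in $\{s_0\le s\le2s_0\}$, where $g'$ is bounded below. So, for small $r$,
\begin{equation}\label{eq5}
\partial_sK\geq0,\qquad \partial_sF_0>0\ \text{ for } s>0,\qquad \partial_sF_0=0\ \text{ for } s\le0 .
\end{equation}
For $s\le0$ we have $\partial_\rho F_0=1-2\beta'$. The critical set of $F_0$ on $B_-$ thus consists of $N_-$ and of the compact set $P=\{s\le0,\ \beta'(\rho)=1/2\}$. The latter lies in $\{K\neq0\}\setminus\overline U$.

On $U$, the function $F_0$ equals $g(s)-\rho$ up to a constant. By hypothesis, we can modify it inside a compact neighborhood $Q\subset U$ of $N_-$ so that it has exactly $a_-$ critical points in $Q$, all non-degenerate and interior. Do the same on $B_+$, and let $F$ be the resulting function on $X$. From now on $U$, $P$ and $Q$ denote the unions of the corresponding sets in $B_-$ and $B_+$. Off $P$, the function $F$ has exactly $a_-+m+a_+$ critical points. They are non-degenerate, and each is interior to $Q$ or outside $\supp K$.

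For small $\epsilon>0$, chosen after $r$ and $F$, put
$$
\phi=\phi_K^1\circ\phi_F^\epsilon .
$$
This is the time-$1$ map of the isotopy which follows first $F$, then $K$. By Step 1, the isotopy is $\delta$-small if $r$ and $\epsilon$ are small enough. The trajectory of a point consists of an \emph{$F$-leg} followed by a \emph{$K$-leg}. We call the point \textbf{free} if its $F$-leg meets $Q$ or ends outside $\supp K$.

\medskip
\noindent\textbf{Step 3: the free points.}
An $F$-leg which meets $Q$ stays in $U$, if $\epsilon$ is small. By \eqref{eq4}, near a free point $\phi$ coincides with $\phi_F^\epsilon$, up to a constant Reeb shift when $X=V$. So a free point is a closing point of $\phi$ if and only if it is one of $\phi_F^\epsilon$, and non-degeneracy means the same for both.

Let $O$ be an open neighborhood of $P$ with closure in $\{K\ne0\}\setminus Q$. For small $\epsilon$, no point of $O$ is free. By Lemma \ref{lemshort}, $\phi_F^\epsilon$ has exactly $a_-+m+a_+$ closing points in $X\setminus O$, all non-degenerate. They are close to the critical points of $F$, so they are free. It remains to prove that every closing point of $\phi$ is free.

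\medskip
\noindent\textbf{Step 4: the other points.}
Let $x$ be a point which is not free. Its $F$-leg avoids $Q$ and ends in $\supp K$. So its whole trajectory lies in, say, $B_-$, and the $F$-leg is a trajectory of $F_0$. Both legs are thus generated by functions of $(s,\rho)$.

\emph{Suppose first that the $F$-leg meets $\{s>0\}$.} Consider the path $\big(\bar p(q(x_t)),\kappa_t\big)$ in $D\times\R$, where $x_t$ is the trajectory of $x$. The map $d\bar p\oplus\mathrm{id}$ kills $v_\rho$. By \eqref{eq3}, the velocity of the path is
$$
\partial_sh\cdot Z,\qquad\text{where}\quad Z=(d\bar p\oplus\mathrm{id})(v_s),
$$
with $h=F_0$ on the first leg and $h=K$ on the second.

As $s$ is invariant under the rotation, $X_s$ is tangent to its fixed set $\Sigma$. Hence $Z=v_s$ along $\Sigma$, and $Z$ does not vanish on the compact set $\Sigma\cap\{0\le s\le3s_0\}$. The vector field $Z$ does not depend on $r$ or $\epsilon$, and the trajectory stays within distance $O(\sqrt r)$ of this compact set and has diameter $O(\sqrt r)$. If $r$ is small enough, uniformly in $x$, there is therefore a linear function $\lambda$, in a chart of $D\times\R$ containing the path, with $d\lambda(Z)>0$ along the whole trajectory.

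By \eqref{eq5}, $\lambda$ is non-decreasing along the path, and it increases strictly while the $F$-leg is in $\{s>0\}$. The path is not closed, so $x$ is not a closing point.

\emph{Suppose now that the $F$-leg lies in $\{s\le0\}$.} Then the $K$-leg lies in $\{s<s_0\}$, and $\partial_sh=0$ along both legs. By \eqref{eq3}, the point $q(x_t)$ only rotates around $D$, with $\rho$ constant. The total angle, measured in turns, is
$$
\epsilon(1-2\beta'(\rho))+\beta'(\rho)=\epsilon+(1-2\epsilon)\beta'(\rho)\in[\epsilon,1-\epsilon].
$$
If $x$ were a closing point, we would have $\rho(x)=0$. Then $x\in N_-\subset Q$ would be free, a contradiction. This proves Proposition \ref{propD}. \qed

\section{Aspherical examples}\label{sec5}

For a group $\Gamma$, let $\gen(\Gamma)$ be its least number of generators, and let $I_\Gamma\subset\Lambda=\Z[\Gamma]$ be the augmentation ideal. A Morse function needs at least $\gen(\Gamma)$ critical points of index $1$, whereas a chain complex only needs enough generators for $I_\Gamma$. This is the source of Damian's examples \cite{Dam02}. We need a version for infinite groups.

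Let $\Gamma$ be polycyclic-by-finite, of Hirsch length $h$. Then $\Lambda$ is Noetherian of Krull dimension at most $h+1$, so by Stafford's theorem its stable rank is at most $h+2$ (\cite{Sta77}, \cite[Chapters 6 and 11]{MR01}). Consequently:
\begin{equation}\label{eq6}
\text{for $l\geq h+3$, any surjection $\Lambda^l\to\Lambda$ is the first coordinate after an elementary change of basis.}
\end{equation}

\begin{lemmasec}\label{lemgap}
Let $X$ be a closed connected manifold whose fundamental group $\Gamma$ is polycyclic-by-finite, of Hirsch length $h$. Suppose that $I_\Gamma$ is generated by $a$ elements as a left ideal, and that $b_2(X)-b_1(X)\geq h+3$. Then
$$\mu(X)\le\Morse(X)-2(\gen(\Gamma)-a).$$
\end{lemmasec}

\begin{proof}
Take a Morse function with $\Morse(X)$ critical points, of which $m_i$ have index $i$, and let $C$ be its complex. By minimality $m_0=1$. Then $m_1\geq\gen(\Gamma)$, and the Morse inequalities give $m_2-m_1\geq b_2-b_1\geq h+3$.

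The image of $\partial:C_1\to C_0=\Lambda$ is $I_\Gamma$. Choose $y_1,\dots,y_a\in C_1$ whose images generate it. Add $a$ pairs in degrees $2$ and $1$, with new basis elements $z_1,\dots,z_a$ in degree $1$. Replace $z_j$ by $z_j'=z_j+y_j$, so that the $\partial z_j'$ generate $I_\Gamma$. By subtracting combinations of the $z'_j$, we turn the $m_1$ original basis elements of degree $1$ into cycles $e_1,\dots,e_{m_1}$. These changes of basis are elementary.

The universal cover has $H_1=0$, so $e_1$ is a boundary. The map which sends a $2$-chain $c$ to the coefficient of $e_1$ in $\partial c$ is therefore surjective. By \eqref{eq6} we may assume that it is the first coordinate. If $c_1$ is the first basis element of degree $2$, we can replace $e_1$ by $\partial c_1$ in the basis, and divide by the pair spanned by $c_1$ and $\partial c_1$.

The other $e_i$ remain cycles, and we repeat the argument $m_1$ times in all. The rank in degree $2$ never drops below $m_2+a-m_1\geq h+3$, so \eqref{eq6} applies at each step. The final complex is simply equivalent to $C$ and has rank $\Morse(X)+2a-2m_1$.
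\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
\textbf{Step 1: the finite group.} Let $G=(A_5)^j$ be a power of the alternating group. By a theorem of Cossey, Gruenberg and Kov\'acs \cite{CGK74}, the augmentation ideal of a direct power of a finite perfect group needs no more generators than that of the group itself. So $I_G$ is generated by two elements. On the other hand, the $j$ projections $G\to A_5$ are distinct, whence $j\le60^{\gen(G)}$. We fix $j$ so large that $2(\gen(G)-2n-1)\geq k$.

\medskip
\noindent\textbf{Step 2: the manifold.} Let $E$ be an elliptic curve, and let $G$ act on the abelian variety $T=E^{G}$ by permuting the factors. The fixed set of any non-trivial element has complex codimension at least $|G|/2>2$. Let $H$ be a very ample divisor on the projective variety $T/G$, and put $c=|G|-2$. Let $S$ be the intersection of $c$ general members of $|\ell H|$, where $\ell\geq1$, and let $\widetilde S\subset T$ be its preimage.

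By Bertini's theorem, $\widetilde S$ is a smooth surface, cut out by a chain of smooth ample divisors, and it avoids the fixed sets. Hence $S=\widetilde S/G$ is smooth. By the Lefschetz theorem, $\widetilde S$ is connected and $\pi_1(\widetilde S)\cong\pi_1(T)$, so that
$$
\pi_1(S)\cong(\Z^2)^{G}\rtimes G .
$$
Give $S$ a K\"ahler form in the class of $H$. Its pull-back to $\widetilde S$, and $c_1(\widetilde S)=-c\ell H$, are restrictions of classes on $T$. As $\pi_2(T)=0$, the surface $S$ is symplectically aspherical.

Let $M=S\times E^{n-2}$, with an integral product K\"ahler form, and let $V$ be a prequantization space over it. Then $M$ is projective and symplectically aspherical.

\medskip
\noindent\textbf{Step 3: the estimate.} The group $\pi_1(M)$ is generated by $G$ and $2+(2n-4)$ further elements $t_i$. Its augmentation ideal is generated by $I_G$ and the $t_i-1$, hence by $2n$ elements. The group $\pi_1(V)$ is an extension of $\pi_1(M)$ by a cyclic group, so its augmentation ideal is generated by $2n+1$ elements. Both groups surject onto $G$. Both are polycyclic-by-finite, with Hirsch length bounded independently of $\ell$.

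The total Chern class of $\widetilde S$ is $(1+\ell H)^{-c}$. Its Euler number is therefore a positive constant times $\ell^{c+2}$. Since $b_1(S)$ does not depend on $\ell$, we get $b_2(S)\to\infty$ as $\ell\to\infty$. By the K\"unneth formula and the Gysin sequence, $b_2-b_1$ tends to infinity for both $M$ and $V$.

For large $\ell$, Lemma \ref{lemgap} thus applies to $X=M$ and to $X=V$, with $a=2n+1$. We have seen in the proof of Theorem \ref{thmA} that $\SM(X)=\mu(X)$. Hence
$$
\SM(X)\le\Morse(X)-2(\gen(G)-2n-1)\le\Morse(X)-k .
$$
The last assertion of the theorem follows from Theorem \ref{thmA}.
\end{proof}

\begin{thebibliography}{CGK74}

\bibitem[Arn65]{Arn65} V.I. Arnold. Sur une propri\'et\'e topologique des applications globalement canoniques de la m\'ecanique classique. \emph{C. R. Acad. Sci. Paris}, 261:3719--3722, 1965.

\bibitem[Arn86]{Arn86} V.I. Arnold. First steps in symplectic topology. \emph{Russian Math. Surveys}, 41(6):1--21, 1986.

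\bibitem[BK26]{BK26} K. Blakey and R. Krutowski. On the strong Arnold conjecture for Grassmannians. arXiv:2611.09694, 2026.

\bibitem[Can22]{Can22} D. Cant. Contactomorphisms of the sphere without translated points. arXiv:2210.11002, 2022.

\bibitem[CGK74]{CGK74} J. Cossey, K.W. Gruenberg, and L.G. Kov\'acs. The presentation rank of a direct product of finite groups. \emph{J. Algebra}, 28:597--603, 1974.

\bibitem[Cha95]{Cha95} M. Chaperon. On generating families. In \emph{The Floer Memorial Volume}, pages 283--296. Birkh\"auser, 1995.

\bibitem[Che96]{Che96} Yu.V. Chekanov. Critical points of quasi-functions and generating families of Legendrian manifolds. \emph{Funct. Anal. Appl.}, 30:118--128, 1996.

\bibitem[CS61]{CS61} W.H. Cockcroft and R.G. Swan. On the homotopy type of certain two-dimensional complexes. \emph{Proc. London Math. Soc.}, 11:194--202, 1961.

\bibitem[Dam02]{Dam02} M. Damian. On the stable Morse number of a closed manifold. \emph{Bull. London Math. Soc.}, 34:420--430, 2002.

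\bibitem[Don96]{Don96} S.K. Donaldson. Symplectic submanifolds and almost-complex geometry. \emph{J. Differential Geom.}, 44:666--705, 1996.

\bibitem[DRG17]{DRG17} G. Dimitroglou Rizell and R. Golovko. The number of Hamiltonian fixed points on symplectically aspherical manifolds. In \emph{Proceedings of the G\"okova Geometry-Topology Conference 2016}, 2017.

\bibitem[Flo89]{Flo89} A. Floer. Cuplength estimates on Lagrangian intersections. \emph{Comm. Pure Appl. Math.}, 42:335--356, 1989.

\bibitem[Giv95]{Giv95} A. Givental. A symplectic fixed point theorem for toric manifolds. In \emph{The Floer Memorial Volume}, pages 445--481. Birkh\"auser, 1995.

\bibitem[Ham26]{One26} \emph{Hamiltonian diffeomorphisms with one or two fixed points}. Preprint, arXiv:2612.09909, 2026.

\bibitem[Hof88]{Hof88} H. Hofer. Lusternik--Schnirelman-theory for Lagrangian intersections. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 5:465--499, 1988.

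\bibitem[Jia26]{Jia26} H. Jiao. A smooth Hamiltonian diffeomorphism with two fixed points on $S^2\times S^2$. arXiv:2609.33626, 2026.

\bibitem[Ker65]{Ker65} M. Kervaire. Le th\'eor\`eme de Barden--Mazur--Stallings. \emph{Comment. Math. Helv.}, 40:31--42, 1965.

\bibitem[LS85]{LS85} F. Laudenbach and J.-C. Sikorav. Persistance d'intersection avec la section nulle au cours d'une isotopie hamiltonienne dans un fibr\'e cotangent. \emph{Invent. Math.}, 82:349--357, 1985.

\bibitem[L\"uc02]{Luc02} W. L\"uck. A basic introduction to surgery theory. In \emph{Topology of High-Dimensional Manifolds}, ICTP Lecture Notes 9, 2002.

\bibitem[Mil65]{Mil65} J. Milnor. \emph{Lectures on the $h$-Cobordism Theorem}. Princeton University Press, 1965.

\bibitem[Mil66]{Mil66} J. Milnor. Whitehead torsion. \emph{Bull. Amer. Math. Soc.}, 72:358--426, 1966.

\bibitem[MR01]{MR01} J.C. McConnell and J.C. Robson. \emph{Noncommutative Noetherian Rings}. Graduate Studies in Mathematics 30. American Mathematical Society, 2001.

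\bibitem[OAI26a]{OAIa} OpenAI. Three fixed points on the symplectic quadric threefold. Preprint, github.com/openai/math, 2026.

\bibitem[OAI26b]{OAIb} OpenAI. A nondegenerate counterexample to the Morse-number Arnold bound. Preprint, github.com/openai/math, 2026.

\bibitem[OAI26c]{OAIc} OpenAI. Hamiltonian fixed points below the stable Morse number in dimension twenty-two. Preprint, github.com/openai/math, 2026.

\bibitem[RO99]{RO99} Yu. Rudyak and J. Oprea. On the Lusternik--Schnirelmann category of symplectic manifolds and the Arnold conjecture. \emph{Math. Z.}, 230:673--678, 1999.

\bibitem[San13]{San13} S. Sandon. A Morse estimate for translated points of contactomorphisms of spheres and projective spaces. \emph{Geom. Dedicata}, 165:95--110, 2013.

\bibitem[Sik87]{Sik87} J.-C. Sikorav. Probl\`emes d'intersections et de points fixes en g\'eom\'etrie hamiltonienne. \emph{Comment. Math. Helv.}, 62:62--73, 1987.

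\bibitem[Sta77]{Sta77} J.T. Stafford. Stable structure of noncommutative Noetherian rings. \emph{J. Algebra}, 47:244--267, 1977.

\bibitem[Ter18]{Ter18} B. Tervil. Translated points for contactomorphisms of prequantization spaces over monotone symplectic toric manifolds. arXiv:1811.09984, 2018.

\end{thebibliography}

\end{document}
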